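\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bbbc}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\centerline{\bf Proof:}\nopagebreak\smallskip\noindent}{\hfill$\square$\par\medskip}

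\begin{document}

\title{On the classification of integrable dispersionless systems in four and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify first order quasilinear systems in $d\geq 4$ independent variables
which are integrable by the method of hydrodynamic reductions. The number of
unknowns is arbitrary, and the dispersion relation is assumed to be irreducible
and non-developable. Every such system is a quotient of a model of one of three
kinds. The first kind is linear up to a reciprocal transformation. The other two,
which we call Chasles and Poisson models, are defined on moduli spaces of bundles
over an algebraic curve of arbitrary genus. It follows that non-degenerate
integrable systems $F(D^ku)=0$ are algebraic, and that all of them come from
linear systems if $k\geq 3$. For $k=1$ we obtain two explicit families, one of
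Monge--Amp\`ere type. The other contains integrable subvarieties of Grassmannians
which are not unirational. This disproves a conjecture of Doubrov, Ferapontov,
Kruglikov and Novikov.
\end{abstract}

\section{Introduction}

This paper deals with quasilinear systems
\begin{equation}\label{Q}
A^1(v)v_{x^1}+\dots+A^d(v)v_{x^d}=0,\qquad d\geq 4.
\end{equation}
Here $x\in T=\bbbc^d$, the unknown $v$ takes values in a connected
$n$-dimensional manifold $X$, and the $A^a$ are $l\times n$ matrices, $l\geq n$.
Everything is complex analytic and local on $X$. The class (\ref{Q}) includes
systems of $m$ equations of any order $k\geq1$ for $m$ unknown functions,
\begin{equation}\label{F}
F(D^ku)=0.
\end{equation}
In this case $v=D^ku$, the manifold $X\subset S^kT^*\otimes\bbbc^m$ is given by
$F=0$, and (\ref{Q}) expresses the equality of mixed derivatives. For $k=1$ one
can view $X$ as a submanifold of codimension $m$ in the Grassmannian
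$\Gr(d,d+m)$.

Integrable systems in four and more dimensions are rare, and several subclasses
have been classified. Doubrov and Ferapontov \cite{DF} showed that a
non-degenerate integrable symplectic Monge--Amp\`ere equation in four dimensions
is equivalent to the wave equation or to one of five heavenly equations. They
conjectured that integrability of an equation $F(u_{ij})=0$ forces the
Monge--Amp\`ere property, and this was proved in \cite{FKN}; see also \cite{BFKN}.
Integrable systems (\ref{Q}) with $l=n=2$ were classified in \cite{FKK}. For
$k=1$, $m=2$, $d=4$ it was shown in \cite{DFKN2} that $X$ is either a linear
section of $\Gr(4,6)$, or the image of a quadratic map given by a construction of
Chasles. These results come from direct computations with the integrability
conditions. For $k=1$ and general $m$, it was conjectured in
\cite[Sect.~6]{DFKN1} that integrable systems are linearly degenerate, and that
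the corresponding varieties $X$ are rational. Our aim is a classification with no
restriction on the number of unknowns or on the order.

Put $\sigma_v(\xi)=\sum A^a(v)\xi_a$ for $\xi\in T^*$. We call system (\ref{Q})
\emph{non-degenerate} if the following conditions hold at each $v$.
\begin{enumerate}
\item[(i)] Apart from components of higher codimension, which we ignore, the
locus $\ker\sigma_v(\xi)\ne0$ is an irreducible hypersurface
$\Xi_v=\{P_v(\xi)=0\}\subset\PP(T^*)$, with $P_v$ irreducible. The kernel is
one-dimensional at a generic point of $\Xi_v$. A \emph{wave} is a pair
$y=(\xi,r)$ where $[\xi]$ is a smooth point of $\Xi_v$ and $r$ spans the kernel.
\item[(ii)] The vectors $r$ span $T_vX$, and the tensors $\xi\otimes r$ span the
space of all first derivatives allowed by (\ref{Q}).
\item[(iii)] The hypersurface $\Xi_v$ is \emph{non-developable}: its tangent
hyperplanes depend on at least two parameters.
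\end{enumerate}
For $l=n$, and for systems (\ref{F}), conditions (i) and (ii) hold as soon as the
determinant of the symbol is irreducible (Lemma~\ref{span}). For a quadric,
condition (iii) means that the rank is at least four.

An $N$-component \emph{hydrodynamic reduction} consists of functions $v(R)$,
$\xi_1(R),\dots,\xi_N(R)$ of $R=(R^1,\dots,R^N)$ such that
\begin{equation}\label{red}
(\xi_i,\partial_iv)\ \text{is a wave},\qquad
\partial_j\xi_i\in\langle\xi_i,\xi_j\rangle\quad(i\ne j).
\end{equation}
The second condition is the compatibility of the equations $dR^i\wedge\xi_i=0$
\cite{Tsarev}, whose solutions give $N$-phase solutions $v(R(x))$ of (\ref{Q}).
The system is \emph{integrable} if, for every $N$, a generic $N$-tuple of waves at
a generic point of $X$ is realised by a reduction. Reductions then depend on
$(d-2)N$ arbitrary functions of one variable, as in the definition of \cite{FK};
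see Sect.~2.

In Sect.~3 we construct three kinds of \emph{models}. A model is a manifold $S$
with a family of waves $(\xi,r)\in T^*\times T_sS$, generic tuples of which are
realised by reductions. The corresponding system says that $ds$ lies in the span
of the tensors $\xi\otimes r$.
\begin{itemize}
\item A \emph{linear model} comes from a linear system with constant
coefficients by a reciprocal transformation, followed by a restriction of the
independent variables to a subspace.
\item A \emph{Chasles model} is attached to a smooth projective curve $C$ and a
morphism $\varphi:\cB\to\cN$ from a line bundle to a vector bundle of rank $d-2$
on $C$.
\item A \emph{Poisson model} is attached in the same way to a skew-symmetric
morphism $\varphi:\cB=\cN^*\otimes L\to\cN$, where $L$ is a line bundle.
\end{itemize}
In the last two cases $S$ is a moduli space of twisted forms of $\varphi$, the
dispersion hypersurface is a projection of the scroll $\PP(\cN^*)$, and there is
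a Lax pair with spectral parameter on $C$.

We say that (\ref{Q}) is a \emph{quotient} of a model if there is a submersion
$\psi$ from an open subset of $S$ to $X$ such that the map
$(\xi,r)\mapsto(\xi,d\psi(r))$ takes generic waves at $s$ onto a dense set of
waves at $\psi(s)$. The substitution $v=\psi(s)$ then takes solutions to
solutions. It changes neither the independent variables nor the dispersion
hypersurface. Our main result is the following.

\begin{theorem}\label{thm1}
A non-degenerate system (\ref{Q}) in dimension $d\geq4$ is integrable if and only
if, near a generic point of $X$, it is a quotient of a linear model, a Chasles
model or a Poisson model.
\end{theorem}

The proof, given in Sect.~4, assigns one of the three types to each integrable
system, and recovers $C$ and $\varphi$ from the first order variation of the
dispersion relation at a single point. In Sect.~5 we apply it to systems
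(\ref{F}).

\begin{theorem}\label{thm2}
Let system (\ref{F}) be non-degenerate and integrable, $d\geq4$. Then $X$ is
contained in an irreducible algebraic variety of the same dimension. This variety
is unirational for the linear and Poisson types, and is dominated by the product
of $\Jac(C)$ and a projective space for the Chasles type. The Chasles type occurs
only for $k=1$, and the Poisson type only for $k\leq2$. Thus for $k\geq3$ every
such system is a quotient of a linear model.
\end{theorem}

Next we determine which models are themselves first order systems (\ref{F}).

\begin{theorem}\label{thm3}
Let $L$ be a line bundle on $C$ with $H^0(L)=H^1(L)=0$. Let $\cN$ be a bundle of
rank $d-2$ and degree $m$, generated by a $d$-dimensional space
$T\subset H^0(\cN)$, such that $\PP(\cN^*)\to\PP(T^*)$ is birational onto a
non-developable hypersurface. Put
$$
\cB=\det\cN^*\otimes L\quad\text{(Chasles case)},\qquad
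\cB=\cN^*\otimes L\quad\text{(Poisson case)}.
$$
Let $\varphi:\cB\to\cN$ be a non-zero morphism, skew-symmetric in the Poisson
case, which induces the zero map on $H^1$. Then the corresponding models are
non-degenerate integrable systems $F(Du)=0$ of $m$ equations for $m$ unknowns.
Moreover:
\begin{enumerate}
\item In the Poisson case the system is of Monge--Amp\`ere type: locally, $X$ is
cut out of $\Gr(d,d+m)$ by $m$ hyperplanes in the Pl\"ucker embedding.
\item In the Chasles case, put $E=\coker\varphi$. There is a fixed
$(d+m)$-dimensional space $V\subset H^0(E)$ such that $X$ consists of the kernels
of the connecting maps $V\to H^1(\cB')$ of extensions
$0\to\cB'\to\cN'\to E\to0$ near the given one. For $C=\PP^1$ this is the image of
a map $\PP^{m(d-1)}\dashrightarrow\Gr(d,d+m)$ given by forms of degree $m$.
\item Conversely, let $F(Du)=0$ be an integrable system whose symbol has
irreducible determinant and non-developable $\Xi$. If it is complete and not of
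linear type, then it arises in this way.
\end{enumerate}
\end{theorem}

Completeness means that the null vector of the symbol is given by a complete
linear system; the precise definition is in Sect.~5.2. For $d=4$, $m=3$,
$C=\PP^1$ the two families are the two alternatives conjectured in
\cite[Sect.~4]{DFKN2}. No completeness assumption is needed in the following
statement, which for $m=2$ extends the classification of \cite{DFKN2} to all
dimensions.

\medskip

\noindent{\bf Corollary.} {\it Let $F(Du)=0$ be an integrable system, $d\geq4$,
whose symbol has irreducible determinant. Suppose that $\Xi$ is non-developable
and non-singular in codimension one. Then either the system is linearisable by a
transformation from $GL(d+m)$, or $m=2$ and $X$ is a linear section of
$\Gr(d,d+2)$ or the image of a quadratic map from $\PP^{2d-2}$.}

\medskip

Curves of higher genus show that the rationality conjecture of \cite{DFKN1} is
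false.

\begin{theorem}\label{thm4}
For every $d\geq4$ and all sufficiently large $m$ there is a non-degenerate,
linearly degenerate, integrable system $F(Du)=0$ whose variety
$X\subset\Gr(d,d+m)$ admits a dominant rational map to the Jacobian of a curve of
genus three. In particular, $X$ is not unirational.
\end{theorem}

Two questions lie outside our scope. We do not treat developable dispersion
hypersurfaces, which occur for three-dimensional systems and for the
four-dimensional generalisation of the dKP equation in \cite{Sergyeyev}. Nor do we
list all quotients of a given model.

Several ideas below have predecessors. The analysis of Gibbons--Tsarev systems
\cite{GT} through their poles, and their relation to moduli of curves, were
developed in three dimensions by Odesskii and Sokolov \cite{OS,Odesskii}. Poisson
models generalise the twistor description of heavenly equations \cite{Penrose}
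and its multi-dimensional versions \cite{DFKN3,KS}. Chasles models generalise the
systems of \cite{Zakharevich,DFKN2}. The use of line bundles without cohomology is
familiar from the theory of determinantal hypersurfaces \cite{Beauville}.

\section{Hydrodynamic reductions and the interaction kernel}

\begin{lemma}\label{span}
Let $\sigma(\xi)$ be a square matrix of forms of degree $k$ with irreducible
determinant $P$. If a row $\alpha(\xi)$ of forms annihilates $\ker\sigma(\xi)$ at
generic points of $P=0$, then $\alpha=c\,\sigma$ for a polynomial row $c$.
\end{lemma}

\begin{proof}
At smooth points of $P=0$ the adjugate matrix is non-zero, and its columns span
the one-dimensional kernel. Hence $\alpha\operatorname{adj}\sigma=Pc$ for a
polynomial row $c$. Now multiply by $\sigma$.
\end{proof}

For $l=n$ we apply this to rows of degrees $0$ and $1$ and obtain (ii). For
system (\ref{F}) the waves have $r=\xi^k\otimes e$, where $e$ is a null vector of
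the $m\times m$ symbol, and we use rows of degrees $k$ and $k+1$.

Let (\ref{Q}) be non-degenerate and integrable. For two waves $y_1,y_2$ at $v$ put
\begin{equation}\label{b}
b_{12}=b(y_1,y_2)=-\frac{(\partial_{r_2}P)(\xi_1)}{dP_{\xi_1}(\xi_2)},
\end{equation}
where $\partial_r$ is the derivative in $v$ and $dP$ the differential in $\xi$.
We call $b$ the \emph{kernel}. It is homogeneous of degrees $1,0,-1,1$ in
$\xi_1,r_1,\xi_2,r_2$. Along a reduction, differentiation of $P_v(\xi_i)=0$ gives
$\partial_j\xi_i=b_{ij}\xi_j+\gamma_{ij}\xi_i$ for some functions $\gamma_{ij}$.
Three generic covectors are independent, so the symmetry of
$\partial_k\partial_j\xi_i$ gives $\partial_k\gamma_{ij}=\partial_j\gamma_{ik}$.
We can therefore rescale $\xi_i$, keeping its initial value, so that
$\gamma_{ij}=0$. The same symmetry then gives $\partial_kb_{ij}=b_{ik}b_{kj}$.

The direction of $r_i=\partial_iv$ is a function of $v$ and $\xi_i$. Hence
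$\partial_i\partial_jv$ is determined by $v,y_i,y_j$ both modulo $r_i$ and modulo
$r_j$. Generically these two vectors are independent: if the direction of $r$
were constant on $\Xi_v$, then $\sigma_v(\xi)r$ would vanish for all $\xi$. Thus
$\partial_i\partial_jv=\Gamma_{ij}$, where $\Gamma_{ij}=\Gamma(v;y_i,y_j)$ is
symmetric and rational in the waves. We arrive at the Gibbons--Tsarev system
\begin{equation}\label{GT}
D_jv=r_j,\qquad D_j\xi_i=b_{ij}\xi_j,\qquad D_jr_i=\Gamma_{ij}\qquad(i\ne j).
\end{equation}
We regard $D_j$ as a derivation acting on functions of $v$ and of the waves
$y_i$, $i\ne j$. Integrability implies that $D_jD_k=D_kD_j$ on functions not
involving $y_j,y_k$, and that
\begin{equation}\label{Darboux}
D_kb_{ij}=b_{ik}b_{kj}.
\end{equation}

Conversely, if the derivations commute, Darboux's theorem
\cite[Livre III, Ch.~I]{Darboux} gives a unique solution with prescribed $v(0)$
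and with the fibre coordinates of $y_i$ prescribed on the $R^i$-axis. A wave has
$d$ fibre coordinates. Two of them are absorbed by rescaling $\xi_i$ and
reparametrising $R^i$, which leaves $(d-2)N$ arbitrary functions.

\section{The three models}

For each model we define a manifold $S$ with a base point $s_0$, its waves, and
commuting derivations $D_j$ satisfying $D_js=r_j$ and $D_j\xi_i=b_{ij}\xi_j$ for
some kernel $b$. As above, this implies (\ref{Darboux}) and the existence of
reductions through generic waves. A quotient map takes reductions to reductions,
so this section proves the sufficiency in Theorem~\ref{thm1}.

\subsection{Linear models}

Let $S$ and $\hat T\supset T$ be vector spaces, $s_0=0$, and let
$\beta:S\to\End\hat T$ be linear. Let $W\subset\hat T^*\times S$ be an irreducible
variety of pairs $(\hat\xi,r)$, invariant under rescaling of either entry. We
require that the vectors $r$ span $S$, and that $\beta(r)=\hat\xi\otimes\tau$ for
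some vector $\tau\in\hat T$ depending on the pair. The waves at $s$ are
\begin{equation}\label{lin}
(\xi,r),\qquad \xi=\hat\xi\circ(1-\beta(s))^{-1}\big|_T,\qquad(\hat\xi,r)\in W.
\end{equation}
The derivation $D_j$ translates $s$ along $r_j$ and fixes $(\hat\xi_i,r_i)$. These
derivations commute, and $D_j\xi_i=b_{ij}\xi_j$ with
$b_{ij}=\hat\xi_i\big((1-\beta(s))^{-1}\tau_j\big)$.

To interpret (\ref{lin}), consider the system with constant coefficients
$ds\in\operatorname{span}\{\hat\xi\otimes r\}$ for a function $s(\hat x)$ on
$\hat T$. On its solutions the form $(1-\beta(s))d\hat x$ is closed. We take its
potential $x$ as the new independent variable, and restrict $x$ to $T$.

\subsection{Chasles and Poisson models}

Let $C$ be a smooth projective curve with canonical bundle $K$. Let $\cN$ be a
bundle of rank $d-2$ generated by $T\subset H^0(\cN)$, and let
$\varphi:\cB\to\cN$ be a non-zero morphism of one of the two kinds described in
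the Introduction. We assume that
\begin{equation}\label{coh}
H^0(\cB)=0,\qquad \varphi:H^1(\cB)\to H^1(\cN)\ \text{is zero}.
\end{equation}
Let $\cE=[\cB\to\cN]$ be the complex placed in degrees $-1,0$, and let
$\HH=\HH^0(\cE)$ be its hypercohomology. Concretely, $\HH$ consists of pairs
$(\nu,w)$, where $\nu$ is a rational section of $\cN$, $w$ is a finite collection
of polar parts of sections of $\cB$, and $\nu-\varphi w$ is regular. They are
taken modulo the trivial pairs $(\varphi\gamma,\gamma)$, where $\gamma$ is a
rational section of $\cB$. By (\ref{coh}) there is an exact sequence
\begin{equation}\label{seq}
0\to H^0(\cN)\to\HH\to H^1(\cB)\to0.
\end{equation}
The last piece of data is a complement $\hat U\subset\HH$ to $H^0(\cN)$.

\medskip

\noindent{\bf The manifold $S$.} The local morphisms $a:\cN\to\cB$ with
$g=1-\varphi a$ invertible form a smooth affine group scheme over $C$, with
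product $a*a'=a+a'-a\varphi a'$. In the Chasles case we call this group $\cG$.
In the Poisson case $\cG$ is the subgroup given by $a^tg=a$. This subgroup is
smooth, since $a^tg-a$ is skew-symmetric and its linearisation
$\delta a^tg-g^t\delta a$ takes all skew-symmetric values. Its elements satisfy
$1-a\varphi=(g^t)^{-1}$. The Lie algebra of $\cG$ is
$$
\g=\cN^*\otimes\cB\quad\text{(Chasles)},\qquad
\g=S^2\cN^*\otimes L\quad\text{(Poisson)}.
$$
The group acts on $\cE$ by $(1-a\varphi,\,1-\varphi a)$. A $\cG$-torsor $s$
therefore defines a twisted complex $\cE_s=[\cB_s\to\cN_s]$ of the same kind.

For any smooth affine group scheme over $C$, the stack of torsors is a smooth
algebraic stack, locally of finite type, and first order deformations of $s$ are
classified by $H^1(\g_s)$ \cite[Prop.~1 and its proof]{Heinloth}. In our case
$\Hom(\cN,\cB)=0$, so torsors near the trivial torsor $s_0$ have no
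automorphisms. A connected Zariski neighbourhood $S$ of $s_0$ is thus a smooth
algebraic space, with
$$
T_sS=H^1(\g_s),\qquad T^*_sS=H^0(\g_s^*\otimes K).
$$

The element $a$ is a homotopy between its own action on $\cE$ and the identity.
For this reason twisting does not change the hypercohomology. Explicitly, let $s$
be given by a cocycle $a_{\alpha\beta}$, so that sections of $\cN_s$ are
collections with $\nu_\alpha=(1-\varphi a_{\alpha\beta})\nu_\beta$. The map
$(\nu_\alpha)\mapsto(\nu_\alpha;\,a_{\alpha\beta}\nu_\beta)$, together with the
obvious map on $\cB_s$, is a quasi-isomorphism from $\cE_s$ to the \v Cech complex
of $\cE$. It is algebraic in families and compatible with repeated twisting. In
particular, suppose that $s$ is obtained by \emph{regluing} near finitely many
points by meromorphic sections $a$ of $\cG$. Then $H^0(\cN_s)$ consists of the
rational sections $\nu$ such that $(1-\varphi a)\nu$ is regular, and it maps to
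$\HH$ by $\nu\mapsto(\nu,a\nu)$.

Conditions (\ref{coh}) persist near $s_0$. For the second one, note that it says
that the surjection $H^1(\cN_s)\to\HH^1(\cE)$ is bijective, and use
semicontinuity. After shrinking $S$ we obtain an algebraic family of subspaces
$H^0(\cN_s)\subset\HH$ complementary to $\hat U$. Each $t\in T$ then has a unique
continuation
\begin{equation}\label{p}
t_s=t+p(s)t\in H^0(\cN_s),\qquad p(s)\in\Hom(T,\hat U).
\end{equation}

\noindent{\bf Waves.} A wave at $s$ is given by a point $\lambda\in C$, a covector
$\xi\in\cN^*_{s,\lambda}$, and a simple polar part $w$ of $\cB_s$ at $\lambda$. In
the Poisson case we require $w$ to be proportional to $\xi$. We regard $\xi$ as
the element $t\mapsto\xi(t_s(\lambda))$ of $T^*$, and put
$r=[\xi\otimes w]\in H^1(\g_s)$. These tensors span the fibres of $\g_s$, so the
vectors $r$ span $T_sS$ by Serre duality.

Extend $\xi_j$ and $w_j$ to local sections, proportional in the Poisson case. The
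vector $r_j$ is represented by the regluing $a=\varepsilon\,\xi_j\otimes w_j$,
$\varepsilon^2=0$, at $\lambda_j$. Another choice of extensions changes $a$ by a
regular term. The regluing leaves the bundles unchanged outside $\lambda_j$, so it
carries along any wave $y_i$ with $\lambda_i\ne\lambda_j$. This defines $D_j$.
Regluings at distinct points commute, and hence so do the $D_j$.

By (\ref{seq}) for $\cE_s$, there is a unique rational section $\nu_j$ of $\cN_s$
such that $(\nu_j,w_j)$ represents an element of $\hat U$. After the regluing,
$t_s$ becomes $t_s+\varepsilon\,\xi_j(t)\nu_j$. Therefore
\begin{equation}\label{modelb}
D_j\xi_i=b_{ij}\xi_j,\qquad b_{ij}=\xi_i(\nu_j(\lambda_i)).
\end{equation}
This completes the construction.

\medskip

\noindent{\bf Remark.} Let $\cD_\lambda(s)\subset T$ be the two-dimensional kernel
of $t\mapsto t_s(\lambda)$. On every solution $s(x)$ of the model, the
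distribution $\cD_\lambda(s(x))$ is integrable for all $\lambda\in C$. Indeed, the
Frobenius condition is linear in $ds$, and for $ds=\xi_j\otimes r_j$ it reduces by
(\ref{modelb}) to $\xi_j\wedge\xi_j=0$. This is the Lax pair.

\medskip

\noindent{\bf Example 1.} Take the Chasles model with $C=\PP^1$, $\cB=\cO(-1)$ and
$\coker\varphi=\cO(1)^{3}$. Then $d=6$, $\dim S=2$, and $\cD_\lambda$ is spanned by
$$
\partial_1-\lambda\partial_2-v^1(\partial_5-\lambda\partial_6),\qquad
\partial_3-\lambda\partial_4-v^2(\partial_5-\lambda\partial_6).
$$
This is the six-dimensional two-component system of \cite{FK,FKK}.

\medskip

\noindent{\bf Example 2.} Take a Poisson model with $d=4$ and
$H^0(L)=H^1(L)=0$. Here $\varphi$ is a section of $\det\cN\otimes L^{-1}$. If its
zeros $\lambda_i$ are simple, then $\HH$ is the sum of the planes
$\cN_{\lambda_i}$, with area forms $\omega_i$. For $t,t'\in H^0(\cN_s)$ the
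rational section $t\wedge t'/\varphi$ of $L$ is determined by its polar parts. It
therefore equals $\omega_\lambda(t,t')$, where
$\omega_\lambda=\sum f_i(\lambda)\omega_i$ and $f_i$ is a section of $L$ with a
single simple pole at $\lambda_i$. Thus $\omega_\lambda\wedge\omega_\lambda=0$ on
$H^0(\cN_s)$. For three points on $\PP^1$ this is the familiar description of
heavenly equations by a family of two-forms.

\section{Classification: proof of Theorem \ref{thm1}}

Let (\ref{Q}) be non-degenerate and integrable, and fix a generic point $v_0$. Let
$Y$ be a resolution of $\Xi=\Xi_{v_0}$. After choosing rational sections $\xi(y)$
and $r(y)$, we can regard $b$ as a rational function on $Y\times Y$. We call a
component of its polar divisor \emph{moving} if it dominates both factors. This
notion does not depend on the choices. A function with no moving poles is a finite
sum $\sum f_\alpha(y_1)g_\alpha(y_2)$, by the K\"unneth formula. If $b$ has no
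moving poles, we say that the system is of \emph{linear type}.

\subsection{Poles of the kernel}

\begin{lemma}\label{poles}
Suppose that $b$ has a moving pole. Then there is a rational map
$\lambda:Y\dashrightarrow C$ onto a smooth projective curve whose generic fibres
are linear spaces $\PP^{d-3}\subset\Xi$, called rulings. The only moving pole of
$b$ is a simple pole along $\lambda_1=\lambda_2$. On each generic ruling, $b_{12}$
is linear in $\xi_1$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a moving polar component. Take $(y_1,y_3)$ generic in $\Delta$ and
$y_2$ generic. Using formula (\ref{b}) to extend $b_{12}$ off the cone, write the
equation $D_3b_{12}=b_{13}b_{32}$ as
$$
b_{13}\big[\partial_{\xi_1}b_{12}(\xi_3)-b_{32}\big]
=-\partial_vb_{12}(r_3)-b_{23}\,\partial_{\xi_2}b_{12}(\xi_3)
-\frac{\partial b_{12}}{\partial r_2}(\Gamma_{23}).
$$
The right-hand side is regular at our point. Hence
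\begin{equation}\label{key}
b_{32}=\partial_{\xi_1}b_{12}(\xi_3)\qquad\text{for }(y_1,y_3)\in\Delta.
\end{equation}

Write $\Delta(y)=\{y_1:(y_1,y)\in\Delta\}$. Let $\Delta'$ be any moving polar
component, possibly $\Delta$ itself. Fix a generic $y_2$ and a component $G$ of
$\Delta'(y_2)$. At a generic point $y_3$ of $G$ the left-hand side of (\ref{key})
tends to infinity. The right-hand side stays bounded unless $y_1$ lies in a
certain divisor depending only on $y_2$. So $\Delta(y_3)$ is supported on this
divisor, and is therefore constant as $y_3$ moves in $G$.

The rational map $y\mapsto\Delta(y)$ to the space of divisors is non-constant,
because $\Delta$ dominates the first factor. It is constant on the divisors $G$,
which cover a dense subset of $Y$. Hence its image is a curve. Let
$\lambda:Y\dashrightarrow C$ be its Stein factorisation. The divisors $G$ are
fibres of $\lambda$. Taking $\Delta'=\Delta$, we see that $\Delta$ contains, with
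a generic point $(y_1,y_3)$, the product $Y_1\times Y_3$ of the fibres through
$y_1$ and $y_3$.

By (\ref{b}), we have $dP_{\xi_1}(\xi_3)=0$ on $\Delta$. Thus all tangent
hyperplanes along $Y_1$ contain the image of $Y_3$, which has dimension $d-3$. By
(iii) these hyperplanes are not all equal, so their intersection $\Pi$ is a linear
space of dimension at most $d-3$. Hence the image of $Y_3$ is $\Pi$, and generic
fibres are linear. In particular the image of $Y_1$ is linear, so it also lies in
all these tangent hyperplanes, and $Y_1=Y_3$. Therefore $\Delta$ is the divisor
$\lambda_1=\lambda_2$. The same argument applies to $\Delta'$, whose rulings are
the divisors $G$. So $\Delta'=\Delta$.

As a function of $y_3$, the denominator $dP_{\xi_1}(\xi_3)$ vanishes only to first
order along $Y_1$: otherwise one hyperplane would be tangent along the whole of
$Y_1$. The pole is therefore simple. Finally, the right-hand side of (\ref{key})
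is linear in $\xi_3$, which gives the last assertion.
\end{proof}

\noindent{\bf Remark.} Let $y_2$ tend to a generic $y_1$ along a generic curve.
Then $dP_{\xi_1}(\xi_2)$ vanishes to second order, while $b_{12}$ has at most a
simple pole. By (\ref{b}), $(\partial_{r_1}P)(\xi_1)=0$. In other words, all
systems considered here are linearly degenerate.

\subsection{The residue}

In the situation of Lemma~\ref{poles}, the rulings form a subbundle
$\cN^*\subset T^*\otimes\cO_C$ of rank $d-2$, and $\PP(\cN^*)\to\Xi$ is
birational. The bundle $\cN$ is generated by $T\subset H^0(\cN)$. We identify
simple polar parts of a bundle $\cB$ at $\lambda$ with the fibre of
$\cB\otimes K^{-1}$.

\begin{lemma}\label{residue}
There is a bundle $\cB$, either of rank one or of the form $\cN^*\otimes L$, and a
birational parametrisation of the waves at $v_0$ by triples $(\lambda,\xi,w)$ as
in Sect.~3.2, with the following properties.
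\begin{enumerate}
\item The components of $r$ are sections of $\g^*\otimes K$ evaluated on
$\xi\otimes w$. They do not all vanish at any point of $C$.
\item We have $b_{12}=\xi_1(B(\lambda_1,\lambda_2)w_2)$, where $B$ is a section of
$\cN\boxtimes(\cB^*\otimes K)$ on $C\times C$ whose only singularity is a simple
pole $\varphi\,d\lambda_2/(\lambda_1-\lambda_2)$ on the diagonal. If
$\cB=\cN^*\otimes L$, then $\varphi$ is skew-symmetric.
\end{enumerate}
\end{lemma}

The two alternatives define the \emph{Chasles type} and the \emph{Poisson type}.

\begin{proof}
Use $\lambda$ as a local coordinate near a generic point of $C$, and put
$A=\cN^*_\lambda$. For two waves on this ruling let
$\rho_{12}=\lim(\lambda_1-\lambda_2)b_{12}$. It is non-zero and linear in $\xi_1$.
Let $M$ be the span of the functions $g=b(y_0,\cdot)$, for generic $y_0$.

Consider the equation $D_2b_{01}=b_{02}b_{21}$. Since $b_{01}$ is homogeneous of
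degree one in $r_1$, this equation determines the action of $D_2$ on the scale of
$r_1$, and shows that $D_2$ has at most a simple pole at $\lambda_1=\lambda_2$.
Its residue $Z$ is a vector at $y_1$, tangent to the set of waves at $v_0$ on the
given ruling. It satisfies
\begin{equation}\label{Z}
Z\xi_1=\rho_{12}\xi_2,\qquad Zg(y_1)=-\rho_{21}\,g(y_2)\quad(g\in M).
\end{equation}
Moreover, $Zr_1=\lim(\lambda_1-\lambda_2)\Gamma_{12}$ is skew-symmetric in
$y_1,y_2$.

Fix a non-zero $h\in M$. For $g\in M$ the ratio $f=g/h$ depends only on $[\xi]$.
By (\ref{Z}),
$$
\rho_{12}h_1\,df_{\xi_1}(\xi_2)=-\rho_{21}h_2\,(f_2-f_1).
$$
Multiplying this by the same equation with the indices interchanged, we get
$df_{\xi_1}(\xi_2)\,df_{\xi_2}(\xi_1)=-(f_2-f_1)^2$. On an affine line in $A$ with
parameter $t$ this reads
$$
(t_2-t_1)^2f'(t_1)f'(t_2)=(f(t_2)-f(t_1))^2.
$$
Integration in $t_2$ shows that $f$ is constant or fractional linear on the line.
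Hence $f$ is a ratio of linear forms on $A$. There are two cases.

\medskip

\noindent{\bf Case 1: all ratios $g/h$ are constant on the rulings.} Then $b_{12}$
is $h_2$ times a function of $\xi_1$ and $\lambda_2$, and
$\rho_{12}=\xi_1(\varphi)h_2$ with $0\ne\varphi\in A^*$. The vector $r$ is a
homogeneous function of degree one of $a=h\xi\in A$. By (\ref{Z}),
$$
Za_1=a_1(\varphi)a_2-a_2(\varphi)a_1.
$$
On the hyperplane $a(\varphi)=1$ the skew-symmetry of $Zr_1$ gives
$dr_{a_1}(a_2-a_1)=dr_{a_2}(a_2-a_1)$. So $r$ is affine on this hyperplane, and
hence linear in $a$. We take $\cB=K$ and $w=h$.

\medskip

\noindent{\bf Case 2: some ratio is not constant on the rulings.} All linear
combinations of the ratios have degree at most one, so they have a common
denominator $\ell(\xi)$. Working over the function field of $C$, we can take
$\ell$ to be a rational section of $\cN$. Put $c=h/\ell(\xi)$. Then
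$g=c\,\ell_g(\xi)$ with $\ell_g$ linear, and $\rho_{12}=c_2\varphi(\xi_1,\xi_2)$
with $\varphi$ bilinear. The second equation (\ref{Z}) becomes
$$
(Zc_1)\,\ell_g(\xi_1)+c_1c_2\big(\varphi(\xi_1,\xi_2)+\varphi(\xi_2,\xi_1)\big)\ell_g(\xi_2)=0.
$$
There are at least two independent forms $\ell_g$. Hence $Zc_1=0$ and $\varphi$ is
skew-symmetric. Write $r=c\,q(\xi)$, where $q$ is rational and homogeneous of
degree two. The skew-symmetry of $Zr_1$ gives $dq_{\xi_1}(\xi_2)=dq_{\xi_2}(\xi_1)$.
Thus $dq_\xi$ is linear in $\xi$, and $q$ is quadratic. We take $L=K$ and
$w=c\,\xi$.

\medskip

In both cases $B$ and the components of $r$ are now rational sections of the
required bundles. Twisting $\cB$ by a divisor, we achieve property 1. It remains
to exclude poles of $B$ along $C\times\{\mu\}$ and $\{\mu\}\times C$.

The first kind is excluded by (\ref{b}). Its numerator is regular in $y_2$, and by
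(iii) a generic tangent hyperplane does not contain the ruling over $\mu$.

For the second kind, resolve the total space of the family $\Xi_v$. Since $v_0$ is
generic, the resolution is smooth over $v_0$ and its fibre is birational to $\Xi$.
The birational map from $\PP(\cN^*)$ to this fibre is defined at a generic point
of the ruling over $\mu$. Near the image of this point we have a holomorphic
parametrisation $\xi=\xi(v,z)$. Differentiating $P_v(\xi(v,z))=0$, we get
$$
b_{12}=\frac{n_1(\partial_{r_2}\xi(v,z_1))}{n_1(\xi_2)},
$$
where $n_1$ is any non-zero multiple of $dP_{\xi_1}$. We can choose $n_1$
holomorphic and non-vanishing at a generic point of the ruling. Then $b_{12}$ is
regular there for generic $y_2$.
\end{proof}

\subsection{Choice of the model}

We now choose a model whose waves at $s_0$ are birationally identified with the
waves at $v_0$, with the same $\xi$ and the same kernel $b$. Where confusion is
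possible, objects belonging to the model carry a tilde. We regard
$\cR=T^*_{s_0}S$ as a space of functions of a wave, and arrange that
\begin{equation}\label{A}
\text{the components of $r$ belong to $\cR$}.
\end{equation}

\noindent{\bf Chasles and Poisson types.} Take the data of Lemma~\ref{residue}. If
$H^0(\cB)\ne0$, twist $\cB$ by a sufficiently negative divisor; this creates no
poles in $B$ or $r$. For a collection $w$ of polar parts put
$$
\nu_w(\lambda)=\sum_\mu\operatorname{res}_\mu B(\lambda,\mu)w(\mu),
$$
the sum being over the support of $w$. The polar part of $\nu_w$ is $\varphi w$.
If $w$ is the polar part of a rational section $\gamma$, the residue theorem gives
$\nu_w=\varphi\gamma$. So $w\mapsto(\nu_w,w)$ defines a section of the map
$\HH\to H^1(\cB)$. This proves (\ref{coh}). We let $\hat U$ be the image of this
section. By (\ref{modelb}) the model has kernel $b$ at $s_0$, and (\ref{A}) holds
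by Lemma~\ref{residue}.

\medskip

\noindent{\bf Linear type.} Let $\hat T$ be the finite-dimensional space of
functions on the cone over $\Xi$ spanned by $T$ and by all
$\tau(y)=b(\cdot,y)$. Let $\hat\xi(y)\in\hat T^*$ be the evaluation at $y$. Let
$\cR$ be any finite-dimensional space of rational functions of $y$, homogeneous of
degree zero in $\xi$ and one in $r$, which contains the components of $r$ and of
$\hat\xi\otimes\tau$. Put $S=\cR^*$ and let $\tilde r(y)\in S$ be the evaluation
at $y$. There is a linear map $\beta$ with $\beta(\tilde r)=\hat\xi\otimes\tau$,
and we obtain a linear model with kernel $b$ at $s_0$. We remain free to enlarge
$\cR$.

\medskip

Near a generic wave choose fibre coordinates $z=(z',z'')$, where $z'$ consists of
$d-1$ components of $\xi$ and $z''$ measures the scale of $r$. Do the same for the
model, so that the coordinates agree over the base points.

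\begin{lemma}\label{match}
After enlarging $\cR$ in the linear case if necessary, the following holds over
the base points: for generic $y_1$, the components of $D_2z_1-\tilde D_2z_1$
belong to $\cR$ as functions of $y_2$.
\end{lemma}

\begin{proof}
By (\ref{A}) the assertion does not depend on the choice of coordinates. The
components $z'$ give zero, because $D_2\xi_1=b_{12}\xi_2$ in both systems. If
$b\not\equiv0$, choose a generic $y_0$ and subtract the two versions of the
equation $D_2b_{01}=b_{02}b_{21}$. We get
$$
\frac{\partial b_{01}}{\partial z_1''}\,\big(D_2z''_1-\tilde D_2z_1''\big)
=\partial_s\tilde b_{01}(\tilde r_2)-\partial_vb_{01}(r_2).
$$
The first factor is non-zero and independent of $y_2$, and the right-hand side
lies in $\cR$.

Suppose that $b\equiv0$ at the generic point $v_0$. Then $\Xi_v$ is independent of
$v$, and the model is linear with $\beta=0$ and $\tilde D_2z_1=0$. Write
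$r=z''\,e(v,y)$, where $e(v,y)$ is a null vector depending rationally on
$y\in Y$. Then $D_2z_1''=z_1''z_2''\kappa_{12}$ with $\kappa$ a rational function
on $Y\times Y$. The symmetry of $\Gamma$ gives the following commutator of vector
fields on $X$:
$$
[e_1,e_2]=\kappa_{12}e_1-\kappa_{21}e_2.
$$
A moving pole of $\kappa$ must therefore lie in the locus $e_1\wedge e_2=0$. This
can happen only if the image of $y\mapsto[e]$ is a curve. The fibres of this map
are then linear spaces $\PP^{d-3}$. A non-developable hypersurface has at most two
such families, since a second fundamental form of rank at least two has at most
two isotropic hyperplanes. So the family is independent of $v$, and we can choose
$e=e(v,\lambda)$, where $\lambda$ is its parameter. On $\lambda_1=\lambda_2$ the
commutator vanishes, while $e_1\wedge e_2$ vanishes to first order only. Hence
$\kappa$ has no moving poles. The functions $z_2''\kappa_{12}$ of $y_2$ therefore
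span a finite-dimensional space, which we add to $\cR$.
\end{proof}

\subsection{Construction of the quotient map}

{\bf Step 1: a formal map.} For a function $f$ on $X$, let $f_N(y_1,\dots,y_N)$ be
the value of $D_N\cdots D_1f$ at $v_0$. It is symmetric and rational in the waves.
We use the same notation for functions on $S$. We claim that there is a formal
power series $g$ on $S$ with $g_N=f_N$ for all $N\geq0$.

Suppose that a polynomial $g$ in local coordinates satisfies $g_j=f_j$ for $j<N$.
Apply $D_N$ to $D_{N-1}\cdots D_1f$, and $\tilde D_N$ to the corresponding
expression for $g$. These two expressions agree over the base points, so
$$
f_N-g_N=(\text{linear in }r_N)-(\text{linear in }\tilde r_N)
+\sum_{i<N}\big(D_Nz_i-\tilde D_Nz_i\big)\frac{\partial f_{N-1}}{\partial z_i}.
$$
By (\ref{A}) and Lemma~\ref{match}, this belongs to $\cR$ as a function of $y_N$.
Being symmetric, it belongs to $S^N\cR$. It can therefore be cancelled by adding a
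homogeneous polynomial of degree $N$ to $g$, which does not affect $g_j$ for
$j<N$. This proves the claim.

Applying the claim to coordinates on $X$, we obtain a formal map
$\psi:(S,s_0)\to(X,v_0)$. If $s(R)$ and $v(R)$ are reductions through the same
generic waves, then
\begin{equation}\label{cong}
\psi(s(R))\equiv v(R)\mod (R^1)^2,\dots,(R^N)^2.
\end{equation}

\noindent{\bf Step 2: the map preserves waves.} We use the following observation.

\medskip

$(*)$ {\it Let $\Phi$ be a formal series in $s$ whose coefficients are holomorphic
functions of the fibre coordinates of $y_1,\dots,y_j$. If
$\tilde D_{j+N}\cdots\tilde D_{j+1}\Phi$ vanishes at $s_0$ for all $N\geq0$, then
$\Phi=0$.}

\medskip

\noindent Indeed, if the lowest term of $\Phi$ has degree $N$, this expression is
its polarisation evaluated on $\tilde r_{j+1},\dots,\tilde r_{j+N}$, and such
vectors span $T_{s_0}S$.

By (\ref{GT}) and (\ref{Darboux}), the derivatives of $\xi_i$ with respect to
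distinct variables $R^j$, $j\ne i$, are universal expressions in the $\xi$'s and
the $b$'s. At the origin they are therefore the same for the two reductions.
Differentiate (\ref{cong}) with respect to $R^1$, or to $R^1$ and $R^2$, and apply
$(*)$. We obtain the formal identities
\begin{gather}
P_{\psi(s)}(\xi_1)=0,\qquad \sigma_{\psi(s)}(\xi_1)\,d\psi(\tilde r_1)=0,\label{waves}\\
d^2\psi(\tilde r_1,\tilde r_2)+d\psi(\tilde D_2\tilde r_1)
=\Gamma\big(\psi(s);\,\xi_1,d\psi(\tilde r_1),\,\xi_2,d\psi(\tilde r_2)\big).\label{second}
\end{gather}
Here $\Gamma$ is extended holomorphically to all values of its arguments near the
given generic pair of waves.

\medskip

\noindent{\bf Step 3: convergence.} Choose finitely many generic pairs of waves,
depending holomorphically on $s$, whose products $\tilde r_1\tilde r_2$ form a
basis of $S^2T_sS$. Then (\ref{second}) expresses all second derivatives of $\psi$
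as holomorphic functions of $s,\psi,d\psi$. On the lines through $s_0$ this is an
ordinary differential equation depending holomorphically on the direction of the
line. Hence $\psi$ converges.

By (\ref{waves}), $\psi$ takes waves to waves. At $s_0$ it induces our birational
identification, so it is dominant on waves at all nearby points. By (ii) it is a
submersion. This completes the proof of Theorem~\ref{thm1}.

\section{Integrable systems $F(D^ku)=0$}

\subsection{Algebraicity: proof of Theorem \ref{thm2}}

Put $U=S^{k-1}T^*\otimes\bbbc^m$, so that $X\subset T^*\otimes U$. The waves have
$r=\xi^k\otimes e=\xi\otimes\eta$, where $\eta=\xi^{k-1}\otimes e\in U$.

For the Chasles and Poisson types, Lemma~\ref{residue} shows that on a ruling $r$
is given by polynomials in $\xi$ of degree one and two, respectively. Since
$\rk\cN\geq2$, the vector $e$ is then also polynomial. Hence $k=1$ and $k\leq2$,
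respectively. It also follows that the components of $\eta$ are rational sections
of $\cB^*\otimes K$ evaluated on $w$. They are regular, because their products
with all $t\in T$ are regular. By Serre duality they define a linear map
$\pi:\hat U\cong H^1(\cB)\to U$. Using (\ref{p}), put
$$
\chi(s)=v_0+\pi\circ p(s).
$$
For the linear type, include the components of $\hat\xi\otimes\eta$ in $\cR$. This
gives a linear map $\alpha:S\to\Hom(\hat T,U)$ with
$\alpha(\tilde r)=\hat\xi\otimes\eta$. Put
\begin{equation}\label{chi}
\chi(s)=v_0+\alpha(s)(1-\beta(s))^{-1}\big|_T.
\end{equation}

We claim that $\psi=\chi$. The two maps have the same value and the same
differential at $s_0$. Along a reduction of the model, the derivative of either
map with respect to $R^i$ has the form $\xi_i\otimes\eta_i$. Equality of mixed
derivatives, together with $\partial_j\xi_i=b_{ij}\xi_j$, gives
$\partial_j\eta_i=b_{ji}\eta_j$. With (\ref{Darboux}) this determines all the
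derivatives $\partial_1\cdots\partial_N$ at the origin. The claim now follows from
$(*)$.

Thus $X$ is locally the image of an algebraic map defined on the irreducible space
$S$, which proves the first assertion. For the linear type $S$ is a vector space.

For the Poisson type, choose waves at distinct points of $C$ such that the vectors
$\tilde r_1,\dots,\tilde r_N$ span $T_{s_0}S$. Extend $\xi_i$ and $w_i$ to
proportional rational sections. For every $c_i\in\bbbc$ the tensor
\begin{equation}\label{finite}
a_i=c_i\,\xi_i\otimes w_i
\end{equation}
is symmetric and satisfies $a_i\varphi a_i=0$, so it lies in $\cG$. Regluing by
these tensors gives a rational map $\bbbc^N\dashrightarrow S$ which is a
submersion at the origin. Hence $S$ is unirational.

For the Chasles type, put $E=\coker\varphi$. The group $\cG$ consists of the local
automorphisms of $\cN$ which induce the identity on $E$. Over a local ring, two
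surjections from free modules of the same rank onto a given module differ by an
isomorphism. Therefore $\cG$-torsors are the same as extensions
\begin{equation}\label{ext}
0\to\cB'\to\cN'\to E\to0
\end{equation}
with $\cB'$ a line bundle and $\cN'$ locally free. If $H^0(\cB')=0$ then
$\Hom(E,\cB')=0$, because $E$ is globally generated. So the spaces
$\Ext^1(E,\cB')$ form a vector bundle over an open subset of a component of
$\Pic(C)$, and this bundle dominates $S$. This completes the proof of
Theorem~\ref{thm2}.

\subsection{First order systems: proof of Theorem \ref{thm3}}

Consider an integrable system $F(Du)=0$ of Chasles or Poisson type whose symbol
has irreducible determinant, and let $\cB$ be given by Lemma~\ref{residue}. The
$m$ components of the null vector $e$ are sections of $\cB^*\otimes K$. They are
independent by Lemma~\ref{span}. We call the system \emph{complete} if they span
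$H^0(\cB^*\otimes K)$.

We start with a computation which serves for both directions of the theorem. In
the Chasles case define $L=\cB\otimes\det\cN$. Let $\cD$ be the kernel of
$T\otimes\cO\to\cN$, and let $\cJ$ be the cokernel of $\g\to T^*\otimes\cB$. Then
$$
\cJ=\cD^*\otimes\cB\quad\text{(Chasles)},\qquad
\cJ=\ker(\Lambda^2T^*\otimes L\to\Lambda^2\cD^*\otimes L)\quad\text{(Poisson)}.
$$
If $\xi\in T^*$ lies on no ruling, multiplication by $\xi$ gives an exact sequence
\begin{equation}\label{J}
0\to\cB\to\cJ\to L^{\oplus c}\to0.
\end{equation}
In the Chasles case the quotient is $\det\cD^*\otimes\cB=L$, and in the Poisson
case it is $\Lambda^2(T^*/\xi)\otimes L$. The tensors $\xi\otimes[w]$ of the waves
span the image of $H^1(\g)\to T^*\otimes H^1(\cB)$, and the cokernel of this map
is $H^1(\cJ)$. So the symbol of the corresponding first order system is the map
$H^1(\cB)\to H^1(\cJ)$ induced by (\ref{J}).

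\medskip

\noindent{\bf Existence.} Suppose that $L$ has no cohomology. The bundle $\cB$
embeds in a sum of copies of $L$, so $H^0(\cB)=0$, and $h^1(\cB)=m$ by
Riemann--Roch. Thus (\ref{coh}) holds. By (\ref{J}), $H^0(\cJ)=0$ and the symbol is
invertible outside the rulings. Hence the map $p$ of (\ref{p}) embeds a
neighbourhood of $s_0$ as a submanifold $X$ of codimension $m$ in
$\Hom(T,\hat U)\subset\Gr(d,V)$, where $V=T\oplus\hat U$.

The determinant of the symbol has degree $m$. It vanishes only on the image of
$\PP(\cN^*)$, an irreducible hypersurface of degree $m$, and is therefore
irreducible. So the system is non-degenerate near the base point. It is a quotient
of the model, and hence integrable.

\medskip

\noindent{\bf Assertion 1.} Let $\langle\,,\rangle$ denote the pairing
$\cB\otimes\cN\to L$. For pairs $(\nu,w)$ and $(\nu',w')$ as in Sect.~3.2, the
expression
$$
\langle w,\nu'\rangle-\langle w',\nu\rangle+\langle w',\varphi w\rangle
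$$
is a well-defined collection of polar parts of $L$. It comes from a unique
rational section $\Theta$ of $L$, which is skew-symmetric in the two pairs. If the
second pair is trivial, equal to $(\varphi\gamma,\gamma)$, then
$\Theta=-\langle\gamma,\nu\rangle$.

Fix a generic $\lambda\in C$. Let $\HH_\lambda$ be the space of pairs regular at
$\lambda$, modulo the trivial pairs with $\gamma(\lambda)=0$. It is an extension of
$\HH$ by the $(d-2)$-dimensional fibre $\cB_\lambda$. Evaluation of $\Theta$ at
$\lambda$ defines a two-form $\Theta_\lambda$ on $\HH_\lambda$. Contracting
$\Theta_\lambda^{d-1}$ with a basis of $\cB_\lambda$, we obtain a constant $d$-form
$\Omega_\lambda$ on $\HH$.

For a torsor $s$ given by (\ref{finite}), the form $\Theta$ vanishes on all pairs
$(\nu,a\nu)$. Thus the preimage in $\HH_\lambda$ of the $d$-plane
$\{t_s:t\in T\}$ has dimension $2d-2$ and contains an isotropic subspace of
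dimension $d$. So $\Omega_\lambda$ vanishes on this $d$-plane. Such torsors are
dense in $S$, and hence $X$ lies in all the hyperplanes $\Omega_\lambda=0$.

We now compute their differentials at $s_0$. The kernel of $\Theta_\lambda$ on
$T\oplus\cB_\lambda$ is the plane $\cD_\lambda$; let $t,t'$ be a basis of it. Up
to a non-zero factor, the derivative of the Pfaffian in a direction
$\dot p\in\Hom(T,\hat U)$ is
$\Theta_\lambda(\dot p\,t,t')+\Theta_\lambda(t,\dot p\,t')$. For
$\dot p=\xi\otimes[w]$, with $\xi\in T^*$ and $w$ arbitrary, this equals
$\theta(\lambda)(t,t')$, where $\theta$ is the rational section of
$\Lambda^2T^*\otimes L$ with polar part $\xi\wedge w$. The restriction of $\theta$
to $\Lambda^2\cD$ corresponds to the class of $\dot p$ under the connecting
isomorphism $H^0(\Lambda^2\cD^*\otimes L)\cong H^1(\cJ)$. So the common kernel of
all these differentials is the tangent space of $X$. Hence $m$ of the hyperplanes
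define $X$ locally.

\medskip

\noindent{\bf Assertion 2.} Here $\HH=H^0(E)$, and the first statement follows
from (\ref{ext}). For $C=\PP^1$ the bundle $\cB'$ is constant, and $S$ is open in
$\PP\Ext^1(E,\cB)$. The connecting map is an $m\times(d+m)$ matrix which is linear
in the extension class. The Pl\"ucker coordinates of its kernel are its maximal
minors.

\medskip

\noindent{\bf Assertion 3.} By completeness $U=H^1(\cB)$, so $h^1(\cB)=m$. Also
$\deg\cN=\deg\Xi=m$. By (ii) the tangent space of $X$ is the image of $H^1(\g)$.
The symbol is invertible for generic $\xi$, so (\ref{J}) gives $H^1(L)=0$.
Riemann--Roch then gives $h^0(\cB)=\rk\cB\cdot h^0(L)$.

Suppose that $h^0(L)>0$. Generic $t_1,\dots,t_{d-2}\in T$ define an injective map
of sheaves $\cB\to L^{\oplus\rk\cB}$, which must be bijective on global sections.
It degenerates at the zeros of $t_1\wedge\dots\wedge t_{d-2}$. Such zeros exist,
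and for generic $t_i$ they are not base points of $L$. At these points the global
sections span the fibre of $L^{\oplus\rk\cB}$, a contradiction. Hence $L$ has no
cohomology and $H^0(\cB)=0$. No twist is then needed in Sect.~4.3, the map $\pi$
is an isomorphism, and $X$ is the image of $p$ up to a translation. This completes
the proof of Theorem~\ref{thm3}.

\subsection{Normal dispersion hypersurfaces: proof of the Corollary}

Suppose first that the system is of linear type. Put
$\mathcal W=\coker(\sigma^t:\cO(-1)^m\to\cO^m)$, where $\sigma$ is the
$m\times m$ symbol. Over the smooth locus of $\Xi\times\Xi$, the kernel is a
rational section of $\cO(1)\boxtimes\mathcal W$. It has no moving poles. By
(\ref{b}) it has no other poles either, since a point which lies in all tangent
hyperplanes is singular. Both sheaves are Cohen--Macaulay, so their sections
extend across the singular locus. Their spaces of global sections are $T$ and
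$U^*$. Thus $b_{12}=\xi_1(\zeta e_2)$ for a linear map $\zeta:U\to T$. In
(\ref{chi}) we then have $\hat T=T$ and $\beta=\zeta\circ\alpha$. The graph of
$\chi(s)-v_0$ is the image of the graph of $\alpha(s)$ under the linear map
$(x,u)\mapsto(x-\zeta u,u)$. So the system is linearisable.

Otherwise $\Xi$ is ruled. Its generic section by a $\PP^3$ is a ruled surface with
isolated singularities which is not a cone. A generic ruling of this surface
misses the singular points, and the adjunction formula gives $m-4=-2$. So $m=2$,
$\Xi$ is a quadric of rank four, $C=\PP^1$ and $\cN=\cO(1)^2\oplus\cO^{d-4}$.

The two families of rulings of $\Xi$ are the level sets of the right and of the
left null vector of $\sigma$. If the pole of $b$ is associated with the first
family, then $e$ is constant on the rulings. On a ruling, (\ref{b}) is then a ratio
of two linear forms in $\xi_2$ without a pole, and so is constant. This is the
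Chasles type, with $\cB^*\otimes K=\cO(1)$. For the second family $e$ is linear
and non-constant on the rulings. This is the Poisson type, with
$\cB^*\otimes K=\cN(-1)$. In both cases $h^0(\cB^*\otimes K)=2$. The system is
therefore complete, and Theorem~\ref{thm3} applies.

\subsection{Non-rational examples: proof of Theorem \ref{thm4}}

Let $C$ be a curve of genus three without automorphisms, and let $L$ be a line
bundle on $C$ without cohomology. Let $\cN$ be a sum of $d-2$ line bundles of large
degrees, of total degree $m$, and let $T\subset H^0(\cN)$ be a generic
$d$-dimensional subspace. Then $\PP(\cN^*)\to\PP(T^*)$ is a generic projection of
a smooth scroll, so it is birational onto a hypersurface.

This hypersurface is non-developable. Indeed, its tangent hyperplane at
$\xi\in\cN_\lambda^*$ is given by the vector $t\in\cD_\lambda$ whose derivative at
$\lambda$ is annihilated by $\xi$. For generic $T$ and $\lambda$ the derivative
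map $\cD_\lambda\to(\cN\otimes K)_\lambda$ is injective. The tangent hyperplanes
therefore fill the lines $\PP(\cD_\lambda)$, and these lines vary with $\lambda$.

Put $\cB=\det\cN^*\otimes L$. Since the degrees are large, $H^1(\cN)=0$ and there
is a non-zero morphism $\varphi:\cB\to\cN$. Theorem~\ref{thm3} gives a
non-degenerate integrable system, which is linearly degenerate by the Remark in
Sect.~4.1. Let $X$ now denote the corresponding algebraic variety.

Consider the map $S\to\Pic(C)$, $s\mapsto\cB_s$. Its differential
$H^1(\cN^*\otimes\cB)\to H^1(\cO)$ is induced by $a\mapsto-a\varphi$. This map of
sheaves has torsion cokernel, so the differential is surjective. Thus $S$
dominates a component of $\Pic(C)$.

For generic $s$, the point $p(s)\in X$ determines the tangent space of $X$, hence
the symbol, and hence the curve in $\PP^{m-1}$ traced by its null vectors. This
curve is $C$ embedded by the complete linear system of the very ample bundle
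$\cB_s^*\otimes K$. Since $C$ has no automorphisms, the embedded curve determines
$\cB_s$. The map $S\to\Pic(C)$ is therefore constant on the generic fibres of $p$,
and it factors through a dominant rational map $X\dashrightarrow\Jac(C)$. Every
rational map from a projective space to an abelian variety is constant, so $X$ is
not unirational. This completes the proof of Theorem~\ref{thm4}.

\end{document}
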